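\documentclass[12pt,leqno,a4paper]{amsart}

\usepackage{amssymb,amsthm,enumerate}

\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\bB}{{\mathbf{B}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bK}{{\mathbf{K}}}
\newcommand{\bP}{{\mathbf{P}}}
\newcommand{\bT}{{\mathbf{T}}}
\newcommand{\RG}{{R\Gamma_{\!c}}}
\newcommand{\Lten}{\otimes^{\mathbf{L}}}
\newcommand{\stmod}{\operatorname{\underline{mod}}}
\newcommand{\tExt}{\widehat{\operatorname{Ext}}{}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
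\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Puig's finiteness conjecture for principal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the principal $p$-blocks of the finite groups with a given Sylow $p$-subgroup have only finitely many source algebras.
\end{abstract}

\maketitle

\section{Introduction}

We fix a prime $p$ and an algebraic closure $k$ of $\FF_p$. The letter $\cO$ stands for any complete discrete valuation ring of characteristic~$0$ with residue characteristic~$p$. All modules are finitely generated.

Puig's finiteness conjecture predicts that, for a given finite $p$-group $P$, only finitely many interior $P$-algebras occur as source algebras of blocks with defect group~$P$ (see \cite[Conjecture~6.4.2]{Lin}). It is known for cyclic groups \cite{Lin96} and for the Klein four group \cite{CEKL}. For principal blocks it has been verified for one family of Sylow subgroups at a time, for instance for $C_3\times C_3$ \cite{Kos} and for dihedral, generalised quaternion and semidihedral groups \cite{KL1,KL2,KLS}; see also \cite{KLTY}. A proof of Donovan's conjecture, the weaker statement about Morita equivalence classes, was recently announced in \cite{OAI}. A Morita equivalence forgets the action of $P$, however, and gives no bound on source algebras.

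We prove Puig's conjecture for all principal blocks, for every $p$ and every $P$, and already over $\ZZ_p$ (Theorem~\ref{thm:main}). Non-principal blocks are not treated.

One step (Lemma~\ref{lem:lift}) uses an observation with which Lassueur and Th\'evenaz \cite{LT} lift endo-$p$-permutation modules. If an endomorphism algebra is a $p$-permutation module, then its fixed points commute with reduction modulo~$p$. A source algebra is an endomorphism algebra of this kind. We use this observation to move the problem to $\FF_p$, where finiteness amounts to a bound on the dimension. We derive this bound from a bound on sources of simple modules.

The proof depends on the classification of finite simple groups and on results of Bonnaf\'e and Rouquier \cite{BR}, but not on \cite{OAI}. It has two further ingredients. One is that parabolic Deligne--Lusztig varieties generate the bounded derived category of the principal block. For varieties attached to tori, Bonnaf\'e, Dat and Rouquier \cite[Theorem~1.2]{BDR} showed that generation of the derived category of the group algebra requires every elementary abelian $p$-subgroup to lie in a torus. The other is that the number of steps in this generation process, taken in the stable category, depends only on a finite amount of $p$-local data.

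\section{Source algebras of principal blocks}

For a finite group $G$, let $b_G\in\FF_pG$ be the principal block idempotent and put $B(G)=kGb_G$. We write $\Br_Q$ for the Brauer homomorphism and $M(Q)$ for the Brauer quotient of a module or complex~$M$.

\begin{rem}\label{rem:blocks}
We use the following standard facts (see \cite{Lin,Nav}). Here $N\trianglelefteq G$ and $P$ is a Sylow $p$-subgroup of $G$.
\begin{enumerate}[(a)]
\item $\Br_Q(b_G)=b_{C_G(Q)}$ for every $p$-subgroup $Q$.
\item $B(G)$-modules restrict to $B(N)$-modules, and $B(G/N)$-modules inflate to $B(G)$-modules. If $G/N$ is a $p$-group, then $b_G=b_N$ and every $G$-stable simple $kN$-module extends uniquely to~$G$.
\item If $N$ is a $p'$-group, then $B(G)\cong B(G/N)$. If $N$ and $G/C_G(N)$ are $p$-groups, then $b_G$ maps to $b_{G/N}$.
\item If $G/N$ is a $p'$-group and $G=NC_G(P)$, then multiplication by $b_G$ is an isomorphism $B(N)\to B(G)$ (Alperin \cite{Alp}, Dade \cite{Dade}).
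\item $B(G)$ has at most $|P|^2$ simple modules (Brauer--Feit).
\end{enumerate}
\end{rem}

Let $i$ be a primitive idempotent of $(\FF_pGb_G)^P$ with $\Br_P(i)\neq0$. Lift it to an idempotent $\hat\imath\in(\ZZ_pG)^P$, and put
$$A_0=i\FF_pGi\,,\qquad A=ikGi\,,\qquad \hat A=\hat\imath\,\ZZ_pG\,\hat\imath\,.$$
The principal block of $\FF_pC_G(P)$ is isomorphic to $\FF_pZ(P)$. Hence $i$ stays primitive over any extension field, and $A_0$, $A$ and $\cO\otimes\hat A$ are the source algebras of the principal block over $\FF_p$, $k$ and $\cO$. We call $i$ a \emph{source idempotent} of~$G$. The functor $M\mapsto iM$ is a Morita equivalence from $B(G)$ to $A$, and the multiplication maps
$$kGi\otimes_{kP}ikG\longrightarrow B(G)\,,\qquad A\otimes_{kP}A\longrightarrow A$$
split as maps of bimodules. The same holds over $\FF_p$ (see \cite[\S6.4]{Lin}).

The next result is due to Puig (see \cite[\S38]{The}). We prove it by the argument of \cite[Lemma~3.1]{LT}.

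\begin{lem}\label{lem:lift}
Let $G$ and $G'$ have the same Sylow $p$-subgroup $P$. If $A_0\cong A_0'$ as interior $P$-algebras, then $\hat A\cong\hat A'$ as interior $P$-algebras.
\end{lem}

\begin{proof}
If $U$ and $V$ are $p$-permutation lattices for a finite group, then so is $\Hom_{\ZZ_p}(U,V)$. Its fixed points are spanned by orbit sums in the case of a permutation lattice, so in all cases they commute with reduction modulo~$p$. In particular, $p$-permutation modules lift uniquely to $p$-permutation lattices.

Identify $A_0$ with $A_0'$. The bimodule $\FF_pGi\otimes_{A_0}i'\FF_pG'$ induces a Morita equivalence between the principal blocks, and it is a summand of $\FF_pG\otimes_{\FF_pP}\FF_pG'$. So it lifts to a $p$-permutation bimodule $M$. The map from the principal block of $\ZZ_pG'$ to $\End_{\ZZ_pG}(M)^{\mathrm{op}}$ is bijective modulo~$p$, hence bijective. The $p$-permutation $\ZZ_p[G\times P]$-lattice $M\hat\imath'$ reduces to $\FF_pGi$, so $M\hat\imath'\cong\ZZ_pG\hat\imath$. Taking endomorphism algebras over $\ZZ_pG$ gives $\hat A'\cong\hat A$.
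\end{proof}

We work with two invariants. Let $\kappa(G)$ be the sum of the Cartan invariants of $B(G)$. For a $kG$-module $M$, let $\mu(M)$ be the largest dimension of an indecomposable summand of $\Res^G_P(M)$, and let $\mu(G)$ be the maximum of $\mu(S)$ over the simple $B(G)$-modules~$S$.

From now on $n$ is a positive integer. A quantity is called \emph{bounded} if it has an upper bound depending only on $p$ and~$n$.

\section{Bounding Cartan invariants}

Varieties are quasi-projective over $\overline{\FF}_r$ for some prime $r\neq p$. We write $\RG(V)$ for the complex of \'etale cohomology with compact support, with coefficients in $k$ unless stated otherwise.

Let a finite group $G$ act on $V$. By Rickard \cite[Theorems~3.2 and~4.2]{Ric}, $\RG(V)$ is represented by a complex in degrees $0,\ldots,2\dim V$ whose terms are summands of finite sums of modules $k[G/G_v]$, with $v\in V$. Its Brauer quotient at a $p$-subgroup $Q$ represents $\RG(V^Q)$. The same holds over $\FF_p$.

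Let $\bH$ be a connected reductive group with an endomorphism $F$, some power of which is a Frobenius map, and put $H=\bH^F$. By a \emph{Deligne--Lusztig variety} for $\bH$ we mean a variety
$$X=\{h\bP\in\bH/\bP\mid h^{-1}F(h)\in\bP xF(\bP)\}\,,$$
where $\bP$ is a parabolic subgroup and $x\in\bH$. Fix an $F$-stable Borel subgroup $\bB$ and an $F$-stable maximal torus $\bT\leq\bB$, with Weyl group $W$. For $w\in W$, let $X_w$ be the variety given by $\bP=\bB$ and $x=w$. Let $Y_w\to X_w$ be the usual torsor under the finite torus $T_w=\bT^{wF}$. We write $\Pi_S$ for the projective cover of a simple module~$S$.

The following statements are proved in \cite[Theorem~A and \S\S8--9]{BR}.
\begin{enumerate}[(i)]
\item The complexes $\RG(Y_w)$ are perfect, and they generate the perfect complexes of $kH$-modules as a thick subcategory.
\item If $S$ is simple and $w$ has minimal length subject to $\RHom_{kH}(\RG(Y_w),S)\neq0$, then $\Pi_S$ occurs in the minimal complex of projective modules representing $\RG(Y_w)$ only in degree $\ell(w)$.
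\item $b_H\RG(Y_w)\cong b_H\RG(Y_w/O_{p'}(T_w))$.
\end{enumerate}

\begin{lem}\label{lem:betti}
Let $X$ be a Deligne--Lusztig variety for $\bH$, let $w\in W$ and let $j\in\ZZ$. The dimension of $H^j(\RG(X_w)\Lten_{kH}\RG(X))$ has an upper bound depending only on $p$, $j$ and $\dim\bH$.
\end{lem}

\begin{proof}
For an $H$-variety $V$, put $h^j(V)=\dim H^j(k\Lten_{kH}\RG(V))$. This number vanishes for $j>2\dim V$ and is subadditive in stratifications. By the K\"unneth formula, we must estimate $h^j(X_w\times X)$.

Stratify $X_w\times X$ by the $\bH$-orbits on $\bH/\bB\times\bH/\bP$, of which there are at most $|W|$. Consider one stratum $V$. After conjugating $\bP$ and changing $x$ accordingly, we have $\bT\leq\bP$, $x\in N_\bH(\bT)$ and $V=\tilde V/\bK$, where
$$\bK=\bB\cap\bP\,,\qquad \tilde V=\{h\in\bH\mid h^{-1}F(h)\in Z\}\,,\qquad Z=\bB w\bB\cap\bP xF(\bP)\,.$$
The Lang map makes $\tilde V$ an $H$-torsor over $Z$, so $h^j(\tilde V)=\dim H^j_c(Z)$.

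The variety $Z$ is specified by a root datum, three parabolic subgroups containing $\bT$ and two elements of~$W$. For given $\dim\bH$ there are finitely many such data, and each defines a scheme of finite type over~$\ZZ$. Constructibility and base change for direct images with compact support, applied over $\ZZ[1/p]$, bound $\dim H^j_c(Z)$ independently of $r$ and~$F$.

The group $\bK$ is connected and solvable. So $\tilde V\to V$ is a composite of at most $\dim\bH$ equivariant torsors $V''\to V'$ under $\mathbb{G}_a$ or $\mathbb{G}_m$. In the first case $h^j(V')=h^{j+2}(V'')$. In the second case the Gysin sequence gives $h^j(V')\leq h^{j+2}(V'')+h^{j+2}(V')$. The lemma follows by descending induction on~$j$ at each step of the tower.
\end{proof}

\begin{prop}\label{prop:DL}
Suppose that $\dim\bH\leq n$ and $|H|_p\leq n$. Then $\kappa(H)$ is bounded, and so is the composition length of $b_HH^*_c(X)$ for every Deligne--Lusztig variety $X$ for~$\bH$.
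\end{prop}

\begin{proof}
Let $D_w$ be the minimal complex of projective modules representing $b_H\RG(Y_w)$. It lies in degrees $0,\ldots,2\ell(w)$, because $kH$ is self-injective. By (iii), it is an iterated extension of $|T_w|_p\leq n$ copies of $b_H\RG(X_w)$.

For $C,C'\in D^b(B(H))$, one of them perfect, let $\langle C,C'\rangle$ be the total dimension of the cohomology of $C\Lten_{kH}C'$. This pairing is symmetric and subadditive in triangles, and $\langle\Pi_S,C\rangle$ is the multiplicity of the dual $S^*$ in $H^*(C)$. Put $\|C\|=\sum_w\langle D_w,C\rangle$. The cohomology of $D_w\otimes_{kH}b_H\RG(X)$ lies in degrees $0,\ldots,4\dim\bH$. Hence Lemma~\ref{lem:betti} bounds $\|b_H\RG(X)\|$, and therefore also $\|D_w\|$.

We claim that there is a bounded constant $c$ such that
\begin{equation}\label{eq:proj}
\langle\Pi_S,C\rangle\leq c\,\|C\|
\end{equation}
for all simple $B(H)$-modules $S$ and all $C$. With Remark~\ref{rem:blocks}(e), this bounds the length of $b_HH_c^*(X)$. It also bounds $\|\Pi_S\|=\sum_w\langle\Pi_S,D_w\rangle$, and then the Cartan invariants $\langle\Pi_{S'},\Pi_S\rangle$. So it remains to prove the claim.

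Define the \emph{level} of $S$ to be the least length of an element $w$ such that $\Pi_S$ occurs in $D_w$. It exists by (i). By (ii), it is also the least length of an element $w$ for which the Euler characteristic of $\RHom_{kH}(\RG(Y_w),S)$ is non-zero. The Lefschetz character of $Y_w$ is integer-valued, so $S$ and $S^*$ have the same level.

We prove (\ref{eq:proj}) by induction on the level $t$, which is at most $\dim\bH$. Let $\lambda(M)$ be the number of composition factors of level less than $t$ of a module~$M$. By the induction hypothesis and the computations just made, $\lambda(H^*(D_w))$ is bounded, and so is $\lambda(\Pi_{S'})$ whenever $S'$ has level less than~$t$.

Let $S$ have level $t$ and choose $w$ of length $t$ such that $\Pi_S$ occurs in $D_w$. By (ii), for $j\neq t$ the term $D_w^j$ is a sum of, say, $a_j$ modules $\Pi_{S'}$ with $S'$ of level less than~$t$. By minimality, the differentials kill the socles and have their images in the radicals. Looking at the head of $D_w^j$ for $j>t$ and at its socle for $j<t$, we get
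$$a_j\leq\lambda(H^j(D_w))+\lambda(D_w^{j+1})\quad(j>t)\,,\qquad a_j\leq\lambda(H^j(D_w))+\lambda(D_w^{j-1})\quad(j<t)\,.$$
Starting from the two ends of the complex, we see that every $a_j$ with $j\neq t$ is bounded. Finally, $\Pi_S$ is a summand of $D_w^t$, so
$$\langle\Pi_S,C\rangle\leq\langle D_w,C\rangle+\sum_{j\neq t}\langle D_w^j,C\rangle\,.$$
The induction hypothesis applies to the last sum, and (\ref{eq:proj}) follows.
\end{proof}

Let $\cA_n$ be the class of groups $G$ with $L\leq G\leq\Aut(L)$ and $|G|_p\leq n$, where $L$ is a non-abelian simple group of order divisible by $p$ and $G/L$ is a $p$-group. We use the classification of finite simple groups, with the order formulae, in the following form. Apart from finitely many exceptions, the socle of a group in $\cA_n$ is
\begin{equation}\label{eq:socle}
L=\bG_0^{F_0}/Z(\bG_0)^{F_0}\,,
\end{equation}
where $\bG_0$ is a simple, simply connected algebraic group of bounded dimension in characteristic $r\neq p$, and $F_0$ is a Steinberg endomorphism. In particular, $\Out(L)$ always has a cyclic subgroup of bounded index (see \cite[\S2.5]{GLS}).

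Part (a) of the next result also follows from \cite{OAI}. The Clifford theory in part (b) follows the pattern of Feit \cite{Feit}.

\begin{prop}\label{prop:red}
Let $G$ range over the finite groups with $|G|_p\leq n$.
\begin{enumerate}[\rm(a)]
\item $\kappa(G)$ is bounded.
\item If $\mu$ is bounded on $\cA_n$, then $\mu(G)$ is bounded.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $O_{p'}(G)=1$. Let $N=F^*(G)$. Then $N/O_p(G)=L_1\times\cdots\times L_t$, where each $L_j$ is non-abelian simple of order divisible by $p$. Thus $t$ is bounded.

The subgroup $G_1$ which centralises $O_p(G)$ and normalises every $L_j$ has bounded index. Since $C_G(N)\leq N$, the kernel of $G_1\to\prod_j\Out(L_j)$ lies in~$N$. Hence $G/N$ has an abelian normal $p'$-subgroup $K_1/N$ of bounded index. By the Frattini argument, $K=NC_{K_1}(P\cap N)$ is normal of bounded index in~$G$. By Remark~\ref{rem:blocks}(d), $B(K)\cong B(N)$.

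(a) By Proposition~\ref{prop:DL} and (\ref{eq:socle}), each $\kappa(L_j)$ is bounded. As $N/C_N(O_p(G))$ is a $p$-group, we have $\kappa(K)=\kappa(N)\leq|O_p(G)|\prod_j\kappa(L_j)$. Every indecomposable projective $B(G)$-module is a summand of a module induced from an indecomposable projective $B(K)$-module, so it has bounded length. Now apply Remark~\ref{rem:blocks}(e).

(b) Let $m$ be a bound for $\mu$ on $\cA_n$, and let $S$ be a simple $B(G)$-module. Then $\Res^G_N(S)$ is semisimple of length at most $|G:K|$, and $P$ permutes its homogeneous components. Let $U$ be a simple constituent, let $Q$ be its stabiliser in $P$, and let $\tilde U$ be its extension to $NQ$. The corresponding homogeneous component is isomorphic to $\tilde U\otimes\Hom_{kN}(\tilde U,S)$ as a $k[NQ]$-module, and the second factor has bounded dimension. So it suffices to bound the dimensions of the indecomposable summands of $\Res_Q(\tilde U)$.

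Write $U=U_1\otimes\cdots\otimes U_t$, where $U_j$ is a simple $B(L_j)$-module. Let $Q_j$ be the stabiliser of $L_j$ in $Q$, and let $G_j\in\cA_n$ be the image of $NQ_j$ in $\Aut(L_j)$. Then $U_j$ extends to a simple $B(G_j)$-module $\tilde U_j$. By uniqueness of extensions, $\tilde U$ is the tensor product of the modules obtained from the $\tilde U_j$ by tensor induction from $NQ_j$ to $NQ$, with one $j$ taken from each $Q$-orbit.

Each $\tilde U_j$ is a direct sum of $Q_j$-stable subspaces of dimension at most~$m$. Therefore $\tilde U$ is a direct sum of subspaces of dimension at most $m^t$ which are permuted by~$Q$. Its indecomposable $kQ$-summands have dimension at most $nm^t$.
\end{proof}

\section{Bounding source algebras by means of sources}

Let $i$ be a source idempotent of $G$. For $Q\leq P$, let $d(G,Q)$ be the maximum of $\dim\Br_Q(i)T$ over the simple $kC_G(Q)$-modules~$T$. Only modules in the principal block contribute, and $d(G,P)=1$. The following lemma is a standard fact from Puig's theory of multiplicity modules.

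\begin{lem}\label{lem:free}
Let $Q<P$ and $j=\Br_Q(i)$. Let $T$ be a simple $kC_G(Q)$-module, let $R$ be its stabiliser in $N_P(Q)$, and extend $T$ to $C_G(Q)R$. Then $jT$ is a $k[R/Q]$-module without non-zero projective summands.
\end{lem}

\begin{proof}
The normal $p$-subgroup $Q$ of $C_G(Q)R$ acts trivially on~$T$. Suppose that $jT$ has a non-zero projective summand. Then there is $f\in\End_k(jT)$ such that $\Tr_Q^R(f)$ is a non-zero idempotent. The map $\Br_Q\colon A^Q\to jkC_G(Q)j$ is onto. So we can choose $a\in A^Q$ such that $\Br_Q(a)$ acts as $f$ on $jT$ and as zero on all other simple $kC_G(Q)$-modules.

Now $\Br_Q(\Tr_Q^P(a))=\Tr_Q^{N_P(Q)}(\Br_Q(a))$ acts on $jT$ as $\Tr_Q^R(f)$. Thus $\Tr_Q^P(a)$ is not nilpotent, and so it is a unit of the local algebra $A^P$. This is impossible, because $\Br_P$ kills it and $\Br_P(i)\neq0$.
\end{proof}

That Puig's conjecture constrains the sources of simple modules is well known (see \cite{DM}). We need an implication in the other direction.

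\begin{prop}\label{prop:local}
Assume that $\mu$ is bounded on the groups whose Sylow $p$-subgroups have order less than~$n$. Let $|G|_p\leq n$.
\begin{enumerate}[\rm(a)]
\item $d(G,Q)$ is bounded for $1\neq Q\leq P$.
\item The $kP$-bimodule $A$ is the direct sum of a projective bimodule and a bimodule of bounded dimension.
\item $\dim A$ has an upper bound depending only on $p$, $n$ and $\mu(G)$.
\end{enumerate}
\end{prop}

\begin{proof}
We estimate $d(G,Q)$ by descending induction on $|Q|$, for all groups with $|G|_p\leq n$ at once. Let $Q<P$, and keep the notation of Lemma~\ref{lem:free}, with $T$ in the principal block. Put $H=C_G(Q)R$, so that $T$ is a simple $B(H)$-module. If $Q\neq1$, then $T$ is a simple $B(H/Q)$-module by Remark~\ref{rem:blocks}(c), so $\mu(T)$ is bounded. If $Q=1$, then $H=G$ and $\mu(T)\leq\mu(G)$.

Let $P'$ be a Sylow $p$-subgroup of $H$, with source idempotent $i'$. Then $T$ is a summand of $kHi'\otimes_{kP'}U$ for some indecomposable summand $U$ of $i'T$. We have $\dim U\leq\mu(T)$, and $Q$ acts trivially on~$U$. Hence $jT$ is a summand of the $kR$-module $jkHi'\otimes_{kP'}U$.

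The module $jkHi'$ is a summand of $kH$, so it has a basis permuted by $R\times P'$. The point stabilisers have the form
$$\Delta=\{(u,h^{-1}uh)\mid u\in D\}\,,\qquad\text{where } h\in H \text{ and } Q\leq D=R\cap hP'h^{-1}\,.$$
An orbit with this stabiliser contributes $\Ind_D^R({}^hU)$ to the tensor product, and this is a free $k[R/Q]$-module when $D=Q$. By Lemma~\ref{lem:free}, $\dim jT$ is at most $n\mu(T)$ times the number of orbits with $D>Q$.

Let $D>Q$. Then $C_H(D)=C_G(D)$ and $\Br_D(j)=\Br_D(i)$. The number of orbits containing a point with stabiliser $\Delta$ is at most
$$\dim\,(jkHi')(\Delta)=\dim\,\Br_D(i)\,kC_G(D)\,h\Br_{D^h}(i')\leq\kappa(C_G(D))\,d(G,D)\,d(H,D^h)\,.$$
This is bounded, by Proposition~\ref{prop:red}(a) and induction. The number of subgroups $\Delta$ is bounded as well. This proves (a), and it bounds $d(G,1)$ in terms of $p$, $n$ and $\mu(G)$.

For $Q=1$ we may take $P'=P$ and $i'=i$. The same count then bounds the number of non-regular orbits of $P\times P$ on a basis of $A$, which proves (b). Part (c) follows from $\dim A\leq\kappa(G)\,d(G,1)^2$.
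\end{proof}

\section{Generating the principal block of an almost simple group}

In this section $G\in\cA_n$ has a socle $L$ of the form (\ref{eq:socle}). We first make field automorphisms algebraic by descent of scalars, a device used in a similar way by Ruhstorfer \cite{Ruh}.

\begin{lem}\label{lem:descent}
There are a semisimple group $\bG$ of bounded dimension with a Steinberg endomorphism $F$, an action of $G$ on $\bG$ by algebraic automorphisms commuting with $F$, and a $G$-equivariant isomorphism $\bG^F/Z(\bG)^F\cong L$, such that each element of $L$ acts on $\bG$ as conjugation by any of its preimages.
\end{lem}

\begin{proof}
Let $\varphi$ be the standard Frobenius map of $\bG_0$ over $\FF_r$. For types $B_2$ and $F_4$ with $r=2$, and for $G_2$ with $r=3$, take instead the special isogeny whose square is this map. Let $\Theta=\Aut(\bG_0)\rtimes\langle\varphi\rangle$, a group of automorphisms of the abstract group $\bG_0$, and let $\deg\colon\Theta\to\ZZ$ be the projection. Then $\Aut(L)=C_\Theta(F_0)/\langle F_0\rangle$ by \cite[\S2.5]{GLS}.

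Let $\tilde G\leq C_\Theta(F_0)$ be the preimage of $G$. Write $\deg(\tilde G)=f\ZZ$ with $f>0$, and $\deg(F_0)=af$. The group $\ZZ/a$ is a quotient of $G/L$, so $a\leq n$. Embed $\tilde G$ in $\Xi=G\times\ZZ$ by $g\mapsto(\bar g,\deg(g)/f)$. Then $\Xi=\tilde G\cdot G=\tilde G\cdot\ZZ$, the index of $\tilde G$ is $a$, and $\tilde G\cap\ZZ=\langle F_0\rangle$. Put
$$\bG=\{u\colon\Xi\to\bG_0\mid u(g\xi)=g(u(\xi))\text{ for all }g\in\tilde G,\ \xi\in\Xi\}\,,$$
with $\Xi$ acting by right translation. Evaluation at coset representatives chosen in $G$ identifies $\bG$ with $\bG_0^a$.

An element of $G$ permutes the factors and applies elements of $\Theta$ of degree~$0$, so it acts algebraically. The generator $1\in\ZZ$ permutes the factors and applies elements of degree~$f$. So it acts as an endomorphism $F$, and $F^a$ is $F_0$ on each factor. The map $u\mapsto u(1)$ is a $G$-equivariant isomorphism $\bG^F\to\bG_0^{F_0}$. Finally, let $x\in L$ be the image of $v\in\bG^F$. For $\xi\in\Xi$, the element $\xi x\xi^{-1}\in L$ is the image of $v(\xi)$, so $u(\xi x)=v(\xi)u(\xi)v(\xi)^{-1}$ for all $u\in\bG$.
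\end{proof}

Let $\cP$ be the variety of all parabolic subgroups of $\bG$, including $\bG$ itself. The group $\bG\rtimes G$ has a bounded number of orbits $\omega$ on $\cP\times\cP$. Each of them gives a $G$-variety of bounded dimension
$$X_\omega=\{x\in\cP\mid(x,F(x))\in\omega\}\,.$$

\begin{lem}\label{lem:fixed}
Let $Q$ be a $p$-subgroup of $G$, and put $\bH=C_\bG(Q)^\circ$.
\begin{enumerate}[\rm(a)]
\item The group $\bH$ is reductive and $F$-stable. The image of $\bH^F$ in $L$ is a normal subgroup of $p$-power index in $C_G(Q)$.
\item Each $X_\omega^Q$ is the disjoint union of a bounded number of open and closed pieces, which are permuted by $C_G(Q)$ and are Deligne--Lusztig varieties for~$\bH$. Every variety $X_w$ of $\bH$ occurs as such a piece for some~$\omega$.
\item The $kC_G(Q)$-module $b_{C_G(Q)}H^*_c(X_\omega^Q)$ has bounded length.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\sigma$ be an automorphism of order $p$ of a connected reductive group $\bK$. By Steinberg \cite[\S8]{Ste}, $\bK^\sigma$ is reductive, and it is connected if $\bK$ is semisimple and simply connected. If $\bK$ is a torus, the norm map shows that the component group of $\bK^\sigma$ has exponent dividing~$p$. A general $\bK$ is an equivariant quotient of a product of two such groups by a finite central subgroup $Y$, and $H^1(\langle\sigma\rangle,Y)$ is a $p$-group. So the component group of $\bK^\sigma$ is always a $p$-group.

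By induction on $|Q|$, the group $\bH$ is reductive and $C_\bG(Q)/\bH$ is a $p$-group. The cokernel of $C_{\bG^F}(Q)\to C_L(Q)$ embeds in the $p$-group $H^1(Q,Z(\bG)^F)$, and $C_G(Q)/C_L(Q)$ is a $p$-group. Normality follows from equivariance.

(b) Let $V$ be $\cP$ or $\omega$. It is a disjoint union of open and closed $\bG$-orbits with separable orbit maps. Let $v\in V^Q$. Since $|Q|$ is prime to $r$, the surjection $\Lie(\bG)\to T_vV$ induces a surjection $\Lie(\bH)\to T_v(V^Q)$ on fixed points. So the $\bH$-orbits on $V^Q$ are open and closed, as in \cite{Rch}.

In particular, the $\bH$-orbits on $\cP^Q$ are complete, so $\bP\cap\bH$ is parabolic in $\bH$ for every $\bP\in\cP^Q$. By Smith theory, the number of these orbits is at most $\dim H^*(\cP)$. By the Bruhat decomposition, $\bH$ then has a bounded number of orbits on $\cP^Q\times\cP^Q$.

Partition $X_\omega^Q$ according to the $\bH$-orbit of $(x,F(x))$ in $\omega^Q$. The pieces are open and closed, and $C_G(Q)$ permutes them. If $\bP'=\bP\cap\bH$, the piece containing $\bP$ is
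$$\{h\bP'\in\bH/\bP'\mid h^{-1}F(h)\in\bP'F(\bP')\}\,.$$
Given $w$, choose a Borel subgroup $\bB'$ of $\bH$ lying in $X_w$, and a cocharacter of $\bH$ defining $\bB'$. The same cocharacter defines a $Q$-stable parabolic subgroup $\bP$ of $\bG$ with $\bP\cap\bH=\bB'$. The piece containing $\bP$ is $X_w$.

(c) By (a) and Remark~\ref{rem:blocks}(b), the module in question is contained in $b_{\bH^F}H^*_c(X_\omega^Q)$. Both $\dim\bH$ and $|\bH^F|_p$ are bounded, so (b) and Proposition~\ref{prop:DL} apply.
\end{proof}

\begin{lem}\label{lem:locgen}
Let $E$ be an elementary abelian $p$-subgroup of $G$, and put $\bar C=C_G(E)/E$. Then $B(\bar C)$ lies in the thick subcategory of $D^b(k\bar C)$ generated by the complexes $\RG(X_\omega^E)$.
\end{lem}

\begin{proof}
Let $\bH=C_\bG(E)^\circ$ and $H=\bH^F$. The image $\bar H=H/Z$ of $H$ in $\bar C$ is normal of $p$-power index. An element of $Z$ acts on $\bG$ as an element of $E$, so $Z\leq Z(\bH)$.

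By (i) and (iii), $B(H)$ lies in the thick subcategory generated by the perfect complexes $\RG(Y_w/O_{p'}(T_w))$. Apply $k\bar H\Lten_{kH}-$. We find that $B(\bar H)$ lies in the thick subcategory of $D^b(k\bar H)$ generated by the complexes $\RG(Y_w/ZO_{p'}(T_w))$. Each of these varieties is an $\bar H$-equivariant torsor over $X_w$ under a $p$-group, so its complex is an iterated extension of copies of $\RG(X_w)$. Since $B(\bar C)=\Ind_{\bar H}^{\bar C}B(\bar H)$, it suffices to treat the complexes $\Ind_{\bar H}^{\bar C}\RG(X_w)$.

Realise $X_w$ as a piece of some $X_\omega^E$, and let $\bar C_1\geq\bar H$ be its stabiliser in $\bar C$. Then $\Ind_{\bar C_1}^{\bar C}\RG(X_w)$ is a summand of $\RG(X_\omega^E)$. Moreover
$$\Ind_{\bar H}^{\bar C}\RG(X_w)\cong\Ind_{\bar C_1}^{\bar C}\bigl(\RG(X_w)\otimes k[\bar C_1/\bar H]\bigr)\,,$$
and all composition factors of $k[\bar C_1/\bar H]$ are trivial. The result follows.
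\end{proof}

To pass from centralisers to $G$, we shrink stabilisers by means of a homogeneous space for a general linear group. This idea goes back to Quillen \cite{Qui}.

\begin{prop}\label{prop:gen}
The complexes $b_G\RG(X_\omega)$ generate $D^b(B(G))$ as a thick subcategory.
\end{prop}

\begin{proof}
Write $b=b_G$, and let $\cT$ be the thick subcategory generated by these complexes. By Carlson \cite[Theorem~2.1]{Car}, the trivial module is a summand of a module filtered by modules induced from elementary abelian $p$-subgroups. Hence $D^b(kG)$ is generated by the modules $k[G/E]$ with $E$ elementary abelian. We prove that $bk[G/E]\in\cT$ by induction on $|E|$. Put $C=C_G(E)$ and $\bar C=C/E$.

Embed $G$ in some $\GL_m(\overline{\FF}_r)$, and put $V=\GL_m/E$ and $V_0=C_{\GL_m}(E)/E$. Both $\GL_m$ and $C_{\GL_m}(E)$ are connected. So $G$ acts trivially on $H^*_c(V)$, and $\bar C$ acts trivially on $H^*_c(V_0)$. In particular $b\RG(X_\omega\times V)\in\cT$.

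The stabilisers in $G$ of the points of $X_\omega\times V$ are elementary abelian of order at most $|E|$. The points with stabiliser of smaller order form an open subvariety $U$. By Rickard's theorem and induction, $b\RG(U)\in\cT$.

The complement of $U$ is the disjoint union of the closed sets $X_\omega^{E'}\times V^{E'}$ with $|E'|=|E|$. Now $V_0$ is a connected component of $V^E=N_{\GL_m}(E)/E$, and its stabiliser in $N_G(E)$ is $C$. So $G\times_C(X_\omega^E\times V_0)$ is open and closed in the complement of~$U$. It follows that
$$b\Ind_C^G\bigl(N\otimes\RG(V_0)\bigr)\in\cT$$
for $N=\RG(X_\omega^E)$. The objects $N\in D^b(k\bar C)$ with this property form a thick subcategory, so by Lemma~\ref{lem:locgen} it also holds for $N=B(\bar C)$.

The cohomology modules of $B(\bar C)\otimes\RG(V_0)$ are direct sums of copies of the projective $k\bar C$-module $B(\bar C)$, and they are not all zero. Thus this complex has a shift of $B(\bar C)$ as a summand, and $b\Ind_C^GB(\bar C)\in\cT$.

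Finally, $bk[G/E]=b\Ind_C^GB(\bar C)\oplus M$, where $M=b\Ind_C^G((1-b_C)k\bar C)$. By Remark~\ref{rem:blocks}(a),
$$M(E)=b_C\Ind_C^{N_G(E)}((1-b_C)k\bar C)=0\,.$$
So the indecomposable summands of $M$ are $p$-permutation modules whose vertices are proper subgroups of~$E$. By induction, $M\in\cT$.
\end{proof}

\section{Counting source algebras}

We write $\stmod$ for the stable module category. As usual, we regard it as the quotient of the bounded derived category by the perfect complexes.

\begin{lem}\label{lem:stable}
Let $P$ be a $p$-group with $|P|\leq n$. Let $C$ be a complex of permutation $\FF_pP$-modules in degrees $0,\ldots,n$, such that $\dim H^*(C(Q))\leq n$ for all $1\neq Q\leq P$. Then $C$ is isomorphic in $\stmod(\FF_pP)$ to a module of bounded dimension.
\end{lem}

\begin{proof}
We may assume that $C$ has no non-zero contractible summand. For $Q\neq1$, let $m_t$ be the multiplicity of $\FF_p[P/Q]$ in $C^t$. We show that $m_t$ is bounded, by descending induction on $|Q|$.

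We have $C(Q)^t=V^t\oplus U^t$, where $V^t$ is a free $\FF_p[N_P(Q)/Q]$-module of rank $m_t$. The module $U^t$ comes from larger subgroups, so it has bounded dimension. No component $\FF_p[P/Q]\to\FF_p[P/Q]$ of the differential of $C$ is invertible. Hence the component $V^{t-1}\to V^t$ has its image in the radical, and
$$m_t\leq\dim U^{t-1}+\dim H^t(C(Q))+\dim C(Q)^{t+1}\,.$$
Descending induction on $t$ bounds $m_t$.

In the stable category, $C$ is therefore built from a bounded number of non-projective transitive permutation modules, by a bounded number of shifts and cones. A shift multiplies dimensions by at most $|P|$, and the result follows.
\end{proof}

The next lemma makes Proposition~\ref{prop:gen} uniform. It rests on Balmer's description of a stable category by a separable monad \cite{Bal}.

\begin{lem}\label{lem:uniform}
There is a bounded constant $c$ with the following property. Let $|G|_p\leq n$, and let $C_1,\ldots,C_s$ be objects of $\stmod(A_0)$, with $s\leq n$. Assume that:
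\begin{enumerate}[\rm(a)]
\item the $\FF_pP$-bimodule $A_0$ and the restrictions of the $C_a$ to $P$ are stably isomorphic to modules of dimension at most~$n$;
\item the objects $k\otimes C_a$ generate $\stmod(A)$ as a thick subcategory.
\end{enumerate}
Then every $A$-module $N$ satisfies
\begin{equation}\label{eq:uniform}
\dim\hat H^0(P,N)\leq c\sum_{a=1}^s\sum_{|t|\leq c}\dim\tExt^t_A(k\otimes C_a,N)\,.
\end{equation}
\end{lem}

\begin{proof}
The left-hand side is the dimension of $\tExt^0_A(A\otimes_{kP}k,N)$. By (b), the module $A\otimes_{kP}k$ is obtained from the $k\otimes C_a$ by finitely many shifts, cones and summands. So a constant $c$ exists for each individual choice of $A_0$ and $C_1,\ldots,C_s$.

The $\FF_pP$-bimodules which are projective on each side, taken modulo projective bimodules, form a monoidal category which acts on $\stmod(\FF_pP)$. By the \emph{configuration} of our data we mean the following:
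\begin{itemize}
\item the group $P$;
\item the object $A_0$ of this monoidal category, with its unit and multiplication;
\item the objects $\Res_P(C_a)$ of $\stmod(\FF_pP)$, with their action maps $A_0\otimes_{\FF_pP}C_a\to C_a$.
\end{itemize}
Since $\FF_p$ is finite, (a) leaves only finitely many configurations up to isomorphism. It therefore suffices to show that the validity of (\ref{eq:uniform}), for a given $c$ and all $N$, depends only on the configuration.

Define a graded category $\cM$ as follows. An object is a pair $(N,\rho)$, where $N\in\stmod(kP)$ and $\rho\colon A\otimes_{kP}N\to N$ is associative and unital in $\stmod(kP)$. A morphism $(N,\rho)\to(N',\rho')$ of degree $t$ is an element $f\in\tExt^t_{kP}(N,N')$ with $f\rho=\rho'(1\otimes f)$. The category $\cM$ depends only on the configuration, and restriction defines a functor $\stmod(A)\to\cM$.

Because $A\otimes_{kP}A\to A$ splits, the map $\rho\colon A\otimes_{kP}N\to N$ has a natural $A$-linear section $\sigma$ for every $A$-module~$N$. If $f$ is a morphism in $\cM$ between two $A$-modules, then $\rho'(1\otimes f)\sigma$ lies in $\tExt^*_A(N,N')$ and restricts to $f\rho\sigma=f$. If $f$ is the restriction of $g\in\tExt^*_A(N,N')$, this element is $g$. So the functor is fully faithful in all degrees.

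Idempotents split in $\stmod(A)$, so the essential image consists of the retracts of the free objects $A\otimes_{kP}U$ with $U\in\stmod(kP)$. This subcategory of $\cM$ depends only on the configuration, and both sides of (\ref{eq:uniform}) can be computed from it.
\end{proof}

\begin{prop}\label{prop:mu}
The number $\mu(G)$ is bounded for the finite groups $G$ with $|G|_p\leq n$.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Thus Proposition~\ref{prop:local} is available. By Proposition~\ref{prop:red}(b), we may assume that $G\in\c A_n$, and that its socle has the form (\ref{eq:socle}).

Consider the objects $C_\omega=i\RG(X_\omega,\FF_p)$ of $\stmod(A_0)$, of which there are a bounded number. By Proposition~\ref{prop:gen}, they generate $\stmod(A)$ after extension of scalars.

By Rickard's theorem, $\Res_P(C_\omega)$ is represented by a complex of permutation modules in a bounded range of degrees. Its Brauer quotient at $Q$ has cohomology $\Br_Q(i)H^*_c(X_\omega^Q,\FF_p)$. For $Q\neq1$, this has bounded dimension by Lemma~\ref{lem:fixed}(c) and Proposition~\ref{prop:local}(a). By Lemma~\ref{lem:stable} and Proposition~\ref{prop:local}(b), the hypotheses of Lemma~\ref{lem:uniform} hold with $n$ replaced by a larger bounded number. So (\ref{eq:uniform}) holds with a bounded constant~$c$.

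Let $S$ be a simple $B(G)$-module. For simple modules $S'$, the length of $\Omega^t(S')$ is at most $\kappa(G)^{|t|}$, and so $\dim\tExt^t_{kG}(S',S)\leq\kappa(G)^{|t|}$. The cohomology of $b_G\RG(X_\omega)$ lies in a bounded range of degrees, and it has bounded length by Lemma~\ref{lem:fixed}(c) with $Q=1$. Together with Proposition~\ref{prop:red}(a), this bounds the right-hand side of (\ref{eq:uniform}) for $N=iS$.

By Lemma~\ref{lem:free}, the $kP$-module $iS$ has no non-zero projective summand. Hence its socle is $\hat H^0(P,iS)$, and $\dim iS\leq|P|\dim\hat H^0(P,iS)$ is bounded. Finally, $S$ is a summand of $\Ind_P^G(iS)$, so the Mackey formula gives $\mu(S)\leq|P|\dim iS$.
\end{proof}

\begin{thm}\label{thm:main}
Let $P$ be a finite $p$-group, and let $G$ range over the finite groups with Sylow $p$-subgroup $P$. Then the source algebras of the principal blocks of $\cO G$ fall into finitely many isomorphism classes of interior $P$-algebras. The same holds over $k$, and $\cO=\ZZ_p$ is allowed.
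\end{thm}

\begin{proof}
Take $n=|P|$. By Propositions~\ref{prop:mu} and~\ref{prop:local}(c), $\dim_{\FF_p}A_0=\dim_kA$ is bounded. So $A_0$ is a finite ring of bounded order. There are only finitely many possibilities for this ring together with its structural map $P\to A_0^\times$. By Lemma~\ref{lem:lift}, there are only finitely many possibilities for the interior $P$-algebra $\hat A$. The source algebras over $k$ and $\cO$ are $k\otimes A_0$ and $\cO\otimes\hat A$.
\end{proof}

\begin{rem}
Isomorphic source algebras give splendidly Morita equivalent blocks. So the principal blocks with a given defect group fall into finitely many splendid Morita equivalence classes over~$\ZZ_p$. We do not obtain an explicit bound on their number, because the constant in Lemma~\ref{lem:uniform} comes from a finiteness argument.

The restriction to principal blocks is used in three essential ways. The defect group is a Sylow subgroup, which bounds the ranks of the composition factors of Lie type. The source algebra is defined over $\FF_p$. Finally, constant coefficients on the varieties $X_\omega$ suffice for generation, even at elementary abelian subgroups which lie in no torus. We do not know how to dispense with these properties, and our argument does not decide Puig's conjecture for arbitrary blocks.
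\end{rem}

\end{document}
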